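\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\girth}{girth}

\begin{document}

\title[Explicit Spectral Gaps and Girth Bounds]
{Explicit Spectral Gaps and Girth Bounds for Cayley Graphs of Special Linear Groups over Finite Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
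Let $r\geq2$ be fixed and $k=2r-1$. We study the Cayley graph of $\SL_2(\FF_p)$ with respect to $r$ random elements, or to the reductions of $r$ fixed integral matrices that generate a free group of rank $r$. We show that with high probability in the first case, and for almost all $p$ in the second, the nontrivial eigenvalues are at most $k^{11/12}+k^{1/12}+o(1)$ in absolute value, and the girth is at least $(\frac12-o(1))\log_k\abs{\SL_2(\FF_p)}$. The first bound holds however thin the group is, and the second improves the constant $\frac13$ of Gamburd, Hoory, Shahshahani, Shalev and Vir\'ag. Similar results hold for $\SL_m$. No product theorem is used.
\end{abstract}

\maketitle

\section{Introduction}

Matrix groups over finite fields are a rich source of sparse graphs with a large spectral gap and no short cycles. The best known examples are the Ramanujan graphs of Lubotzky, Phillips and Sarnak \cite{LPS88} and of Margulis \cite{Mar88}, where the generators are arithmetic and the eigenvalues are controlled by automorphic forms. Computations \cite{LaRo92, RiSa19} suggest that random generators have almost as good a spectrum. What can be proved for random generators, or for generators of a thin subgroup of $\SL_2(\ZZ)$, is much weaker. In this paper we give explicit bounds in both situations.

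In \cite{BoGa08}, Bourgain and Gamburd proved that the Cayley graphs of $\SL_2(\FF_p)$ are expanders, for random generators as well as for generators of any non-elementary subgroup of $\SL_2(\ZZ)$. Breuillard and Gamburd \cite{BrGa10} showed that for almost all $p$ the gap is uniform in the generators, and Breuillard, Green, Guralnick and Tao \cite{BGGT15} treated random generators of simple groups of bounded rank. These works rest on product theorems such as Helfgott's \cite{Hel08}, and give no value for the gap. Kowalski \cite{Kow13} made the argument for $\SL_2$ effective, but the resulting constants are extremely small. Gaps of a reasonable size come from the counting method of Sarnak and Xue \cite{SaXu91}, which needs the group to be large. For instance, the results of Gamburd \cite{Gam02} and of Calder\'on and Magee \cite{CaMa} on the associated hyperbolic surfaces require a limit set of dimension greater than $\frac56$ and $\frac45$ respectively. This leaves the problem of finding such a gap for an arbitrary thin group, or for a random pair of elements.

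In \cite{GHSSV09}, Gamburd, Hoory, Shahshahani, Shalev and Vir\'ag studied the girth of a random Cayley graph of degree $k+1$. For $\SL_2(\FF_p)$ they obtained the lower bound
\[ \left(\tfrac13-o(1)\right)\log_k\abs{\SL_2(\FF_p)}, \]
and for other simple algebraic groups the same bound with $\frac13$ replaced by the reciprocal of the dimension. Their proof adds up the probabilities of the individual relations, and it is not known how far the result is from the truth.

We approach both problems through the moments
\begin{equation}\label{moments}
\sum_{g\in\SL_2(\FF_p)}R_n(g)^{\sigma},
\end{equation}
where $R_n(g)$ is the number of reduced words of length at most $n$ that represent $g$. An optimal bound for $\sigma=2$ amounts to the Sarnak--Xue density hypothesis, formulated for graphs by Golubev and Kamber \cite{GoKa22}. We prove the optimal bound for $\sigma=\frac43$, on average over the generators or over the prime. This is enough for an explicit spectral gap, and the same argument raises the constant in the girth bound to $\frac12$.

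\section{Statements of Main Results}

Fix integers $m,r\geq2$, and put
\[ d=m^2-1,\qquad k=2r-1,\qquad G_q=\SL_m(\FF_q). \]
Let $F$ be the free group on $r$ letters, and let $S_n$ and $B_n$ be the sets of reduced words of length exactly $n$ and at most $n$. Both have size $\asymp k^n$. Implied constants depend only on $m$, $r$ and $\varepsilon$ unless we say otherwise.

For $x=(x_1,\ldots,x_r)\in G_q^r$, the adjacency operator of the Cayley graph is
\[ Tf(g)=\sum_{i=1}^r\left(f(gx_i)+f(gx_i^{-1})\right). \]
We write $\lambda(x)$ for its norm on the functions of mean zero, and $\girth(x)$ for the least length of a nontrivial reduced word $w$ with $w(x)=1$. The analogue of \eqref{moments} that we estimate is
\[ M_n(x)=\sum_{g\in G_q}\abs{\{w\in B_n: w(x)=g\}}^{1+1/d}. \]

\begin{theorem}\label{mainthm}
Let $q$ be a prime power, and let $x$ be uniformly distributed in $G_q^r$. For all $n\geq1$ and $\varepsilon>0$ we have
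\begin{equation}\label{estM}
\mathbb{E}\,M_n(x)\ll k^{\varepsilon n}\left(k^n+\frac{k^{n(1+1/d)}}{q}\right)
\end{equation}
and
\begin{equation}\label{estgirth}
\mathbb{P}(\girth(x)\leq2n)\ll\frac{k^{n(1+1/d+\varepsilon)}}{q}.
\end{equation}
\end{theorem}

For $0\leq\theta\leq\frac12$, put
\[ \lambda_\theta=k^{1-\theta}+k^{\theta}. \]
Thus $\lambda_0$ is the degree of the graph and $\lambda_{1/2}$ is the Ramanujan bound. Let $\CN(x,\theta)$ be the number of eigenvalues of $T$, counted with multiplicity, of absolute value at least $\lambda_\theta$.

\begin{cor}\label{corgap}
Let $x$ be as in Theorem \ref{mainthm}, and let $\varepsilon>0$.
\begin{enumerate}
\item With probability tending to $1$ as $q\to\infty$, we have
\[ \CN(x,\theta)\leq\abs{G_q}^{m^2\theta+\varepsilon}\qquad\text{for all }0\leq\theta\leq\tfrac12. \]
\item We have $\mathbb{P}(\lambda(x)\geq\lambda_\theta)\ll q^{m^2\theta-1/(m+1)+\varepsilon}$. In particular, with probability tending to $1$,
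\begin{equation}\label{gap}
\lambda(x)\leq k^{1-\theta_m}+k^{\theta_m}+\varepsilon,\qquad\text{where }\theta_m=\frac{1}{m^2(m+1)}.
\end{equation}
\end{enumerate}
\end{cor}

\begin{cor}\label{corgirth}
For every $\varepsilon>0$, with probability tending to $1$ as $q\to\infty$,
\begin{equation}\label{girth}
\girth(x)\geq\left(\frac{2}{m^2}-\varepsilon\right)\log_k\abs{G_q}.
\end{equation}
\end{cor}

For $m=2$ the constants are $\theta_2=\frac1{12}$ and $2/m^2=\frac12$. We comment on the strength of these results.

\begin{remark}
The estimate \eqref{estM} is sharp apart from the factor $k^{\varepsilon n}$. Indeed, for every $x$ we have $M_n(x)\geq\abs{B_n}$, and H\"older's inequality gives $M_n(x)\geq\abs{B_n}^{1+1/d}/q$.
\end{remark}

\begin{remark}
The corollaries fall short of the expected truth. The density hypothesis asks for the exponent $2\theta$ in place of $m^2\theta$, and Rivin and Sardari \cite{RiSa19} conjecture that for $m=2$ one may take $\frac12$ in place of $\theta_2$. We prove neither statement, and we do not determine the asymptotic size of the girth.
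\end{remark}

We now turn to fixed generators. Let $K$ be an algebraically closed field. Following \cite{BGGT12}, we call a homomorphism $\rho:F\to\SL_m(K)$ \textit{strongly dense} if it is injective and every non-cyclic subgroup of $F$ has Zariski dense image. When $m=2$ every injective $\rho$ is strongly dense, because proper algebraic subgroups of $\SL_2$ are virtually solvable.

\begin{theorem}\label{thmfixed}
Suppose that $a\in\SL_m(\ZZ)^r$ defines a strongly dense homomorphism, and let $a_p$ be its reduction modulo the prime $p$. For all $n,P\geq1$ and $\varepsilon>0$,
\[ \sum_{p\leq P}M_n(a_p)\ll k^{\varepsilon n}\left(Pk^n+k^{n(1+1/d)}\right), \]
and the number of primes $p$ with $\girth(a_p)\leq2n$ is $O(k^{n(1+1/d+\varepsilon)})$. The implied constants may also depend on $a$.
\end{theorem}

\begin{cor}\label{corfixed}
Let $a$ be as in Theorem \ref{thmfixed}. Then
\[ \abs{\{p\leq P:\lambda(a_p)\geq\lambda_\theta\}}\ll_a P^{1+m^2\theta-1/(m+1)+\varepsilon}. \]
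Moreover, for each $\varepsilon>0$ there is $c>0$ such that \eqref{gap}, \eqref{girth} and the bound in Corollary \ref{corgap}(1) hold with $x=a_p$ for all but $O_a(P^{1-c})$ primes $p\leq P$.
\end{cor}

\begin{example}
For any integer $b\geq2$, the matrices
\[ \begin{pmatrix}1&b\\0&1\end{pmatrix},\qquad\begin{pmatrix}1&0\\b&1\end{pmatrix} \]
generate a free group, which has infinite index in $\SL_2(\ZZ)$ when $b\geq3$. For almost all $p$, the nontrivial eigenvalues of the corresponding $4$-regular graph are at most $3.834$ in absolute value. The Ramanujan bound is $3.464\ldots$. The same number $3.834$ works for any other free pair in $\SL_2(\ZZ)$, and with high probability for a random pair in $\SL_2(\FF_q)$.
\end{example}

The proofs use the determinant method of Bombieri and Pila \cite{BoPi89} and Heath-Brown \cite{HB02}, applied at many primes at once as in the work of Salberger \cite{Sal23}. The principle that a set which is badly distributed modulo many primes must be algebraic also underlies Walsh's inverse sieve theorem \cite{Wal12}. The main task is to show that our determinants are nonzero. For this we prove in Section \ref{secwords} that words do not concentrate on subvarieties, even on those of exponentially large degree.

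\section{Some preliminaries}

In this section and the next, $K$ is an algebraically closed field of any characteristic, and $G=\SL_m$ is regarded as a hypersurface in the affine space of dimension $e=m^2$ over $K$. Subvarieties are closed and reduced, but may be reducible. The degree of a subvariety is the sum of the degrees of its irreducible components. Left translations are linear, so they preserve degrees. For $Y\subseteq G$, let $H_Y(t)$ be the dimension of the space of functions on $Y$ given by polynomials of degree at most $t$.

We need two estimates for $H_Y$. The first is Chardin's bound \cite{Cha89}: if $Y$ has pure dimension $j$, then
\begin{equation}\label{chardin}
H_Y(t)\leq\binom{t+j}{j}\deg Y.
\end{equation}
The second concerns the finite degree Zariski closure (see \cite{NiWa15}). It is a form of the lower bound of Chardin and Philippon \cite{ChPh99}, and we include a proof.

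\begin{lemma}\label{lem:closure}
Let $Y\subseteq G$ and let $t\geq1$ be an integer. Let $Z$ be the set of common zeros in $G$ of the polynomials of degree at most $t$ that vanish on $Y$, and let $Z_i$ be the union of the $i$-dimensional irreducible components of $Z$. Then
\[ t^i\deg Z_i\ll H_Y(t). \]
\end{lemma}
\begin{proof}
We first claim the following. If $f_1,\ldots,f_e$ have degree at most $t'$ and $a$ is an isolated common zero, then some polynomial of degree at most $et'$ is nonzero at $a$ and vanishes at all other common zeros. Write
\[ f_\mu(x)-f_\mu(y)=\sum_{\nu=1}^e g_{\mu\nu}(x,y)(x_\nu-y_\nu),\qquad J=\det(g_{\mu\nu}), \]
with $\deg g_{\mu\nu}<t'$. Let $R$ be the local ring of $K[y]/(f_1,\ldots,f_e)$ at $a$. By Wiebe's theorem (\cite{Wie69}, see also \cite[Section 2.3]{BrHe93}), $J(a,y)$ generates the socle of $R$, so it is nonzero in $R$. If $b\neq a$ is a common zero, then $\sum_\nu g_{\mu\nu}(b,y)(b_\nu-y_\nu)=0$ in $R$ for every $\mu$. Some $b_\nu-y_\nu$ is a unit, so $J(b,y)=0$ in $R$ by Cramer's rule. The claim follows on applying to $J(x,y)$, in the variable $y$, a linear functional on $R$ that does not kill $J(a,y)$.

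Now take general affine linear forms $\ell_1,\ldots,\ell_i$. Their common zero set $L$ meets $Z_i$ transversally in $\deg Z_i$ smooth points, each lying on only one component of $Z$. These points are isolated in $Z\cap L$, which is defined by equations of degree at most $mt$. If we take $e$ general linear combinations of these equations, they have only finitely many common zeros outside $Z\cap L$, so the points remain isolated. By the claim, for each $a\in Z_i\cap L$ there is a polynomial $Q_a$ of degree at most $emt$ that is nonzero at $a$ and zero at the other points of $Z_i\cap L$.

The products of the $Q_a$ with the monomials in $\ell_1,\ldots,\ell_i$ are linearly independent on $Z_i$. Indeed, consider $\sum_aQ_aP_a(\ell)$ with the $P_a$ not all zero. Let $h$ be the least degree of a monomial occurring in any $P_a$, and choose $a$ where it occurs. The forms $\ell_\nu$ are local parameters of $Z_i$ at $a$, so the sum vanishes there to order exactly $h$. Hence, with $C=em+1$,
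\[ H_Z(Ct)\geq\binom{t+i}{i}\deg Z_i. \]

Finally, $H_Z(t)$ counts the standard monomials of degree at most $t$ for a graded monomial order. A divisor of a standard monomial is standard, so dividing all exponents by $C$ and rounding down shows that $H_Z(Ct)\leq C^eH_Z(t)$. Since $H_Z(t)=H_Y(t)$, the lemma follows.
\end{proof}

Strong density enters through the next lemma. We identify $F$ with its image in $G(K)$.

\begin{lemma}\label{lem:haagerup}
Suppose that $F\to G(K)$ is strongly dense. Let $\CB$ be a finite set of irreducible subvarieties of $G$ of dimension $j<d$. For an irreducible subvariety $c$, put $\mu(c)=\abs{\{g\in S_s:gc\in\CB\}}$. Then
\[ \sum_c\mu(c)^2\deg c\leq(s+1)^2\abs{S_s}\sum_{c\in\CB}\deg c. \]
\end{lemma}
\begin{proof}
The degree is constant on each $F$-orbit, so it suffices to treat one orbit $F/H$, where $H$ is the stabilizer of some $c$ of dimension $j$. The set of $g\in G$ with $gc\subseteq c$ is closed, and it is not $G$ because $c\neq G$. Thus $H$ is cyclic, and in particular amenable. It follows that $\ell^2(F/H)$ is weakly contained in $\ell^2(F)$. By Haagerup's inequality \cite{Haa79}, the operator $\sum_{g\in S_s}g$ has norm at most $(s+1)\abs{S_s}^{1/2}$ on $\ell^2(F)$, and hence on $\ell^2(F/H)$. We apply it to the indicator function of $\CB$.
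\end{proof}

The last lemma is the usual local estimate of the determinant method \cite{BoPi89, HB02}. Let $E(h)$ be the least possible sum of the degrees of $h$ distinct monomials in $d$ variables. At most $s^d$ monomials have degree less than $s$, so $E(h)\geq\frac h2\lfloor(h/2)^{1/d}\rfloor$. Therefore
\begin{equation}\label{estE}
h^{1+1/d}\ll h+E(h).
\end{equation}

\begin{lemma}\label{lem:local}
Let $R$ be a complete Noetherian local ring with maximal ideal $\fm$. Let $g_1,\ldots,g_h\in\SL_m(R)$ be congruent modulo $\fm$, and let $f_1,\ldots,f_h$ be polynomials over $R$ in the matrix entries. Then $\det(f_\mu(g_\nu))\in\fm^{E(h)}$.
\end{lemma}
\begin{proof}
Write $g_\nu=g_1(1+y_\nu)$, where $y_\nu$ has entries in $\fm$. The equation $\det(1+y)=1$ expresses the last diagonal entry of $y$ as a power series over $\ZZ$ in the other $d$ entries. So each $f_\mu(g_1(1+y))$ is a power series over $R$ in $d$ variables. Expand the determinant by multilinearity. A term in which a monomial is used twice is zero, and every other term lies in $\fm^{E(h)}$.
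\end{proof}

\section{Estimation of the number of words on a subvariety}\label{secwords}

For $1\leq j\leq d$, define
\begin{equation}\label{def:Lambda}
\Lambda_j(n)=\sup\left(\frac{\abs{S_n\cap Y}^{j+1}}{\deg Y}\right)^{1/j},
\end{equation}
where the supremum is over all $K$, all strongly dense $F\to G(K)$, and all nonempty subvarieties $Y\subseteq G$ of pure dimension $j$. We first bound these quantities, and then use the bound to construct interpolating polynomials.

\subsection{The quantities $\Lambda_j(n)$}

Clearly $\Lambda_j(n)\leq\abs{S_n}^2$ and $\Lambda_d(n)\leq\abs{S_n}^{1+1/d}$. We show that proper subvarieties do essentially no better than $G$ itself. As in the zero estimates of transcendence theory \cite{Phi86}, we intersect a variety with its translates.

\begin{lemma}\label{lem:Lambda}
For $1\leq j\leq d$ and every $\varepsilon>0$, we have $\Lambda_j(n)\ll k^{n(1+1/d+\varepsilon)}$.
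\end{lemma}
\begin{proof}
Put $\gamma_j=\limsup_n\frac1n\log_k\Lambda_j(n)$ and $\gamma=\max_j\gamma_j$. Suppose that $\gamma>1+1/d$, and let $j$ be the largest index with $\gamma_j=\gamma$. Then $j<d$. Choose $\tau\in(0,1/d)$ such that $\gamma_i<\gamma-2\tau$ for all $i>j$, and then choose
\[ \delta=\frac{\tau}{5d},\qquad 0<\eta<\min\left\{\frac{\delta}{2d},\ \gamma-1-\frac1d\right\}. \]
In this proof implied constants may depend on these parameters.

Write $N=k^n$. For infinitely many $n$ there are a strongly dense homomorphism and a subvariety $Y$ of pure dimension $j$ such that
\begin{equation}\label{extremal}
\abs{A}D\geq N^{\gamma-\eta},\qquad\text{where }A=S_n\cap Y,\quad D=\left(\frac{\abs{A}}{\deg Y}\right)^{1/j}.
\end{equation}
Take a large such $n$. Since $\abs{A}\ll N$, we have $D\gg N^{1/d}$. Put $t=\lceil DN^{-\tau}\rceil$, so that $t\asymp DN^{-\tau}$, and let $Z$ and $Z_i$ be attached to $Y$ and $t$ as in Lemma \ref{lem:closure}. By that lemma and \eqref{chardin},
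\begin{equation}\label{degZ}
\deg Z_i\ll t^{j-i}\deg Y\ll\abs{A}t^{-i}.
\end{equation}

\textit{Step 1: few words of $A$ lie on larger components.} If $i>j$ and $\abs{A\cap Z_i}\geq\abs{A}/(2d)$, then \eqref{def:Lambda} and \eqref{degZ} give
\[ \Lambda_i(n)\gg\abs{A}t\geq N^{\gamma-\eta-\tau}. \]
This is impossible for large $n$, since $\eta<\tau$. Hence the set $A_1=A\setminus\bigcup_{i>j}Z_i$ has at least $\abs{A}/2$ elements.

\textit{Step 2: few words lie on proper intersections of translates.} Let $s=\lfloor\delta n\rfloor$ and $n'=n-s$. Each word in $S_n$ is uniquely a product $gu$ with $g\in S_s$ and $u\in S_{n'}$. For $u\in S_{n'}$ put
\[ \Gamma(u)=\{g\in S_s:gu\in A_1\}. \]
Call $u$ \textit{bad} if there are $g,g'\in\Gamma(u)$ and an irreducible component $c$ of $g'^{-1}Y$ such that $u\in c$ and $gc\not\subseteq Z$.

Fix $g,g'$, and let $b$ be the number of words that are bad because of this pair. For each component $c$ of $g'^{-1}Y$ with $gc\not\subseteq Z$, choose a polynomial $f_c$ of degree at most $t$ that vanishes on $Y$ but not identically on $gc$. Since $gu\in Y$, each of our $b$ words $u$ lies in one of the sets $\{y\in c:f_c(gy)=0\}$. By B\'ezout's theorem, their union is empty or has pure dimension $j-1$ and degree at most $t\deg Y$. If $j=1$, this gives $b\leq t\deg Y\ll\abs{A}N^{-\tau}$. If $j>1$, it gives
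\[ b^j\leq t\deg Y\cdot\Lambda_{j-1}(n')^{j-1}\ll t\deg Y\cdot N^{(\gamma+\eta)(j-1)}, \]
whereas by \eqref{extremal}
\[ \abs{A}^j=D\deg Y\cdot(\abs{A}D)^{j-1}\geq D\deg Y\cdot N^{(\gamma-\eta)(j-1)}. \]
In both cases $b\ll\abs{A}N^{-\tau/d+2\eta}$. So the number of words $gu\in A_1$ with $u$ bad is
\[ \ll\abs{S_s}^3\abs{A}N^{-\tau/d+2\eta}\ll\abs{A}N^{-2\delta+2\eta}=o(\abs{A}). \]
Let $U$ be the set of $u\in S_{n'}$ that are not bad and have $\Gamma(u)\neq\emptyset$. For large $n$ we conclude that
\begin{equation}\label{good}
\sum_{u\in U}\abs{\Gamma(u)}\geq\frac{\abs{A}}{4}.
\end{equation}

\textit{Step 3: the remaining words give a better example.} Let $\CB$ be the set of components of $Z_j$. For $u\in U$, choose $g'\in\Gamma(u)$ and a component $c_u$ of $g'^{-1}Y$ containing $u$. For every $g\in\Gamma(u)$, the $j$-dimensional variety $gc_u$ lies in $Z$. It contains the point $gu\in A_1$, which is on no component of $Z$ of larger dimension. Hence $gc_u\in\CB$. In the notation of Lemma \ref{lem:haagerup}, this shows that $\abs{\Gamma(u)}\leq\mu(c_u)$.

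By \eqref{good} and a dyadic decomposition, there is $M$ with $1\leq M\leq\abs{S_s}$ such that the set $U'=\{u\in U:M\leq\mu(c_u)<2M\}$ satisfies
\[ \abs{U'}\gg\frac{\abs{A}}{nM}. \]
Let $Y'$ be the union of the $c_u$ with $u\in U'$. It contains $U'$, and Lemma \ref{lem:haagerup} and \eqref{degZ} give
\[ \deg Y'\ll\frac{n^2k^s\deg Y}{M^2}. \]
Since $M\ll k^s$, we obtain
\[ \Lambda_j(n')^j\geq\frac{\abs{U'}^{j+1}}{\deg Y'}\gg\frac{\abs{A}^{j+1}}{n^{j+3}M^{j-1}k^s\deg Y}\gg\frac{(\abs{A}D)^j}{n^{j+3}k^{js}}. \]
Together with \eqref{extremal}, this yields
\[ \Lambda_j(n')\gg n^{-4}k^{\gamma n'+(\gamma-1)s-\eta n}\gg n^{-4}k^{\gamma n'+\delta n/(2d)} \]
for arbitrarily large $n'$. This contradicts $\gamma_j=\gamma$.
\end{proof}

\subsection{Interpolation on sets of words}

Let $A\subseteq G(K)$ be finite. We say that $u\in A$ is \textit{separated in degree $t$} if some polynomial of degree at most $t$ vanishes on $A\setminus\{u\}$ but not at $u$.

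\begin{lemma}\label{lem:interp}
Suppose that $F\to G(K)$ is strongly dense. Let $n\geq1$, $\varepsilon>0$, and let $A\subseteq B_n$ be nonempty. Then there is an integer $t\geq1$ with
\[ \abs{A}t\ll k^{n(1+1/d+\varepsilon)} \]
such that at least half of the elements of $A$ are separated in degree $t$.
\end{lemma}
\begin{proof}
Put $L=k^{n(1+1/d+\varepsilon/2)}$. We first show that there is a constant $c\in(0,1]$ such that
\begin{equation}\label{hilb}
H_V(t)\geq\frac{c\abs{V}}{n}\qquad\text{whenever }\emptyset\neq V\subseteq B_n\text{ and }t\geq\frac{L}{\abs{V}}.
\end{equation}
Let $Z_i$ be attached to $V$ and $t$ as in Lemma \ref{lem:closure}. For some $i$ and some $\nu\leq n$, the set $V'=V\cap S_\nu\cap Z_i$ has $\gg\abs{V}/n$ elements. If $i=0$, then $\deg Z_i\geq\abs{V'}$. If $i\geq1$, then Lemma \ref{lem:Lambda} gives $\Lambda_i(\nu)\ll L/n\ll\abs{V'}t$, so
\[ \deg Z_i\geq\abs{V'}^{i+1}\Lambda_i(\nu)^{-i}\gg\abs{V'}t^{-i}. \]
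In either case \eqref{hilb} follows from Lemma \ref{lem:closure}.

Now let $\eta=c/(4n)$ and $t_0=\lceil L/(\eta\abs{A})\rceil$. We regard each point as a linear functional on the polynomials of degree at most $t_0$. Starting from $A$, as long as more than $\eta\abs{A}$ points remain, \eqref{hilb} allows us to remove a linearly independent set of at least $c\eta\abs{A}/n$ points. This gives a partition
\[ A=A_0\cup I_1\cup\ldots\cup I_h,\qquad\abs{A_0}\leq\eta\abs{A},\qquad h\ll n^2, \]
with each $I_\nu$ independent. Let $A'$ be the set of points of $A$ in the linear span of $A_0$. Then $H_{A'}(t_0)\leq\eta\abs{A}<c\abs{A}/(2n)$, so \eqref{hilb} forces $\abs{A'}<\abs{A}/2$.

Let $u\in A\setminus A'$. There is a polynomial of degree at most $t_0$ that vanishes on $A_0$ but not at $u$. For each $\nu$ there is also a polynomial of degree at most $t_0+1$ that vanishes on $J=I_\nu\setminus\{u\}$ but not at $u$. This is clear if $u$ is not in the span of $J$. Otherwise choose $v\in J$ with a nonzero coefficient in the expansion of $u$. Then $u$ is not in the span of $J\setminus\{v\}$, and one more linear factor takes care of $v$. The product of these $h+1$ polynomials separates $u$ in degree $t=(h+1)(t_0+1)$. Since $\abs{A}t\ll n^3L$, the lemma is proved.
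\end{proof}

\section{The proof of Theorem \ref{mainthm}}

We construct the determinant in a form that also serves for Theorem \ref{thmfixed}. Let $\CO$ be a Noetherian domain, and let $\rho:F\to\SL_m(\CO)$ be strongly dense over the algebraic closure of the fraction field. For a maximal ideal $\fp$ with finite residue field, let $x_\fp$ be the reduction of the tuple of generators. For nonzero $\Delta\in\CO$, let $\ord_\fp\Delta$ be the largest $h$ with $\Delta\in\fp^h$.

\begin{lemma}\label{lem:det}
Let $n\geq1$ and $\varepsilon>0$. There is a nonzero $\Delta\in\CO$ with the following properties.
\begin{enumerate}
\item $\Delta$ is a product of $O(n)$ determinants $\Delta_\nu$. The entries of $\Delta_\nu$ are monomials of degree at most $t_\nu$ evaluated at points of $\rho(B_n)$, where $t_\nu\geq1$, and its size $h_\nu$ satisfies $h_\nu t_\nu\ll k^{n(1+1/d+\varepsilon)}$.
\item For every $\fp$, we have $M_n(x_\fp)\ll n(k^n+\ord_\fp\Delta)$.
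\item If $\girth(x_\fp)\leq2n$, then $\Delta\in\fp$.
\end{enumerate}
\end{lemma}
\begin{proof}
Start with $A_1=B_n$. If $A_\nu$ is nonempty, let $t_\nu$ be given by Lemma \ref{lem:interp}, let $I_\nu$ be the set of elements of $A_\nu$ that are separated in degree $t_\nu$, and put $A_{\nu+1}=A_\nu\setminus I_\nu$. The process ends after $O(n)$ steps, and the $I_\nu$ partition $B_n$.

Consider the matrix $(f(\rho(w)))$, with rows indexed by $w\in A_\nu$ and columns by the monomials $f$ of degree at most $t_\nu$. Let $h_\nu\leq\abs{A_\nu}$ be its rank over the fraction field, and let $\Delta_\nu$ be a nonzero minor of size $h_\nu$. Then $\Delta=\prod\Delta_\nu$ satisfies (1). Deleting a row indexed by an element of $I_\nu$ lowers the rank. In particular, all such rows occur in $\Delta_\nu$.

Let $R_\nu(g)$ be the number of $w\in I_\nu$ with $w(x_\fp)=g$. We apply the Laplace expansion to $\Delta_\nu$ along the corresponding groups of rows, and use Lemma \ref{lem:local} in the completion of $\CO$ at $\fp$. This gives $\ord_\fp\Delta_\nu\geq\sum_gE(R_\nu(g))$. By H\"older's inequality and \eqref{estE},
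\[ M_n(x_\fp)\ll n\sum_\nu\sum_gR_\nu(g)^{1+1/d}\ll n\sum_\nu\left(\abs{I_\nu}+\ord_\fp\Delta_\nu\right), \]
which proves (2).

If $\girth(x_\fp)\leq2n$, there are distinct $u,v\in B_n$ with $u(x_\fp)=v(x_\fp)$. After interchanging them if necessary, we have $u\in I_\nu$ and $v\in A_\nu$ for some $\nu$. The rows other than $u$ have rank $h_\nu-1$ over the fraction field, so they have rank at most $h_\nu-1$ modulo $\fp$. The row $u$ is congruent to the row $v$. Hence $\Delta_\nu\in\fp$, which proves (3).
\end{proof}

We now prove the theorem. Let $X=\SL_m^r$ over $\FF_q$, let $\CO$ be its coordinate ring, and let $\rho$ be the tautological homomorphism. We check that $\rho$ is strongly dense. By the theorem of Breuillard, Green, Guralnick and Tao \cite{BGGT12}, $\SL_m$ over an uncountable algebraically closed field contains a strongly dense free subgroup of rank two, and hence one of rank $r$. So some specialization $\rho_0$ of $\rho$ is strongly dense, and in particular $\rho$ is injective. If $H$ is a non-cyclic subgroup of $F$, then for every $t$ we have
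\[ H_{\rho(H)}(t)\geq H_{\rho_0(H)}(t)=H_G(t), \]
because the rank of a matrix does not increase under specialization. Thus $\rho(H)$ is Zariski dense.

Let $\Delta$ be given by Lemma \ref{lem:det}. Inversion on $\SL_m$ is polynomial, so $\Delta$ is represented by a polynomial of degree $O(n^2k^{n(1+1/d+\varepsilon)})$ in the entries of $x$. By Gaussian elimination, a fixed product of elementary matrices with variable entries defines a surjective morphism $\varphi:\mathbb{A}^l\to X$, with $l$ and $\deg\varphi$ bounded in terms of $m$ and $r$. For each $y\in G_q^r$, the polynomial $\Delta_y(z)=\Delta(y\varphi(z))$ is therefore nonzero. Its order of vanishing at $z\in\FF_q^l$ is at least the order of $\Delta$ at the point $y\varphi(z)$.

The Schwartz--Zippel lemma with multiplicities \cite{DKSS13} states that the orders of vanishing of a nonzero polynomial $f$ at the points of $\FF_q^l$ add up to at most $q^{l-1}\deg f$. If $y$ and $z$ are independent and uniform, then $x=y\varphi(z)$ is uniform in $G_q^r$. Hence
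\[ \mathbb{E}\,\ord_x\Delta\ll\frac{n^2k^{n(1+1/d+\varepsilon)}}{q}. \]
As $\varepsilon$ is arbitrary, \eqref{estM} follows from part (2) of Lemma \ref{lem:det}, and \eqref{estgirth} from part (3).

\section{Proof of Corollaries \ref{corgap} and \ref{corgirth}}

Let $f(g)$ be the number of $w\in S_n$ with $w(x)=g$, where $n\geq2$. Convolution with $f$ is a polynomial $P_n(T)$ in the adjacency operator, with
\[ P_1=T,\qquad P_2=T^2-(k+1),\qquad P_{n+1}=TP_n-kP_{n-1}\quad(n\geq2). \]
If $\lambda=\alpha+\beta$ with $\alpha\beta=k$, this recurrence gives
\[ P_n(\lambda)=\alpha^n+\beta^n+(k-1)\sum_{i=0}^{n-2}\alpha^i\beta^{n-2-i}. \]
When $\abs{\lambda}\geq\lambda_\theta$, the numbers $\alpha,\beta$ are real and of the same sign, and one of them has absolute value at least $k^{1-\theta}$. So $\abs{P_n(\lambda)}\geq k^{n(1-\theta)}$.

The Hausdorff--Young inequality for the finite group $G_q$ \cite{Kun58}, with the conjugate exponents $1+1/d$ and $d+1$, reads
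\[ \frac{1}{\abs{G_q}}\sum_\lambda\abs{P_n(\lambda)}^{d+1}\leq\Big(\sum_gf(g)^{1+1/d}\Big)^d, \]
where $\lambda$ runs over the eigenvalues of $T$ with multiplicity. The right hand side is at most $M_n(x)^d$. Choose $n$ with $k^n\asymp q^d$, and put $\Xi(x)=M_n(x)/k^n$. We obtain
\begin{equation}\label{density}
\CN(x,\theta)\ll q^{d(d+1)\theta}\,\Xi(x)^d,
\end{equation}
uniformly in $\theta$. By \eqref{estM} we have $\mathbb{E}\,\Xi\ll q^{\varepsilon}$ for every $\varepsilon>0$. Since $\abs{G_q}\asymp q^d$ and $d+1=m^2$, part (1) of Corollary \ref{corgap} follows from Markov's inequality.

For part (2) we use the multiplicity argument of Sarnak and Xue \cite{SaXu91}. An eigenspace of $T$ in the functions of mean zero is a representation of $G_q$ under left translation, and it has no nonzero invariant vector. Every nontrivial complex representation of $G_q$ has dimension $\gg q^{m-1}$, by Landazuri and Seitz \cite{LaSe74}. Thus \eqref{density} shows that
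\begin{equation}\label{largeXi}
\lambda(x)\geq\lambda_\theta\quad\Longrightarrow\quad\Xi(x)\gg q^{1/(m+1)-m^2\theta}.
\end{equation}
Markov's inequality now gives the stated probability. Taking $\theta$ slightly smaller than $\theta_m$, we get \eqref{gap}.

Finally, the right hand side of \eqref{estgirth} can be made to tend to $0$ if $n\leq(\frac{d}{d+1}-\eta)\log_kq$ with $\eta>0$ fixed. Since $\log\abs{G_q}\sim d\log q$, this proves Corollary \ref{corgirth}.

\section{The case for fixed generators}

Here implied constants may depend on $a$. We apply Lemma \ref{lem:det} with $\CO=\ZZ$. There is a constant $C$ such that the entries of $w(a)$ are at most $C^n$ in absolute value for all $w\in B_n$. Therefore $\abs{\Delta_\nu}\leq h_\nu!\,C^{nh_\nu t_\nu}$. Since $\Delta$ is a nonzero integer,
\[ \sum_p\ord_p\Delta\leq\log_2\abs{\Delta}\ll n^2k^{n(1+1/d+\varepsilon)}. \]
Theorem \ref{thmfixed} follows on summing parts (2) and (3) of Lemma \ref{lem:det} over the primes.

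To deduce Corollary \ref{corfixed}, consider the primes $P/2<p\leq P$ and choose a single $n$ with $k^n\asymp P^d$. Then \eqref{density} and \eqref{largeXi} hold for each of these primes with $q=p$ and $x=a_p$, and Theorem \ref{thmfixed} gives
\[ \sum_{P/2<p\leq P}\Xi(a_p)\ll P^{1+\varepsilon}. \]
By \eqref{largeXi}, only $O(P^{1+m^2\theta-1/(m+1)+\varepsilon})$ of them have $\lambda(a_p)\geq\lambda_\theta$. Similarly, for small fixed $\eta>0$, all but $O(P^{1-\eta/2})$ of them have $\Xi(a_p)\leq P^{\eta}$, and for these \eqref{density} gives the bound for $\CN(a_p,\theta)$.

For the girth we take $n=\lfloor(1-\eta)\frac{d}{d+1}\log_kP\rfloor$ in Theorem \ref{thmfixed}. Then only $O(P^{1-\eta/2})$ primes have $\girth(a_p)\leq2n$. Choosing $\eta$ small in terms of $\varepsilon$ and summing over dyadic ranges completes the proof of Corollary \ref{corfixed}.

\end{document}
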